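\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmK}{\mathrm{K}}
\newcommand{\Hl}{\mathrm{H}^{\ell^1}}
\newcommand{\Hv}{\mathrm{H}^{\mathrm{bv}}}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Integrable chains, central extensions, and the homology of measure-preserving full groups}
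\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{\vspace{-2\baselineskip}}
\begin{abstract}
\noindent
The full group of an ergodic, probability measure preserving equivalence relation is a simple group that determines the relation. We address the problem of computing its homology as a discrete group. For every such relation, we identify the Schur multiplier with an integral $\ell^1$--homology group. For every stable relation, we determine the homology in all degrees. In particular, the full group of the hyperfinite relation is acyclic, and this property characterizes the hyperfinite relation among the treeable ones.
\end{abstract}

De la Harpe and McDuff~\cite{HM83} proved that many large automorphism groups are acyclic, among them the group of measure-preserving transformations of a non-atomic Lebesgue space of infinite measure. Their method needs infinitely many disjoint copies of a given piece of the space, and a finite invariant measure rules that out. In this paper, we study the homology of Dye's full groups in the finite case. Let $R$ be a {\it $\mathrm{II}_1$ relation}: an ergodic, measure-preserving, countable Borel equivalence relation on a non-atomic standard probability space. Its {\it full group}~$[R]$ consists of the measure-preserving transformations whose graphs lie in~$R$. The abstract group~$[R]$ determines~$R$~\cite{Dye63}, and it is simple by work of Fathi~\cite{Fat78} and Eigen~\cite{Eig81}, so that its first homology vanishes. As far as we know, none of the higher homology groups has been determined for any~$R$. The first case to decide is that of the hyperfinite $\mathrm{II}_1$ relation~$R_0$, which is the orbit relation of every free ergodic probability measure preserving action of an infinite amenable group~\cite{Dye59,OW80}.

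\begin{theoremABC}\label{A}
The full group of the hyperfinite $\mathrm{II}_1$ relation is acyclic: $\rmH_n([R_0];\bbZ)=0$ for all $n\geqslant1$.
\end{theoremABC}

Here and below, all groups are discrete. Theorem~\ref{A} is a special case of a computation for all {\it stable} relations, those with $R\cong R\times R_0$~\cite{JS87}. The answer involves the groups~$\Hl_*(R;A)$, the homology of the complex of integrable $A$--valued functions on tuples of equivalent points. It is proved as Theorem~\ref{thm:stable}.

\begin{theoremABC}\label{B}
If $R$ is a stable $\mathrm{II}_1$ relation, then $\rmH_*([R];\bbZ)$ is isomorphic, in positive degrees, to the free graded-commutative $\bbQ$--algebra on $\bigoplus_{n\geqslant2}\Hl_n(R;\bbR)$.
\end{theoremABC}

It follows that a stable relation has an acyclic full group if and only if its bounded cohomology vanishes in positive degrees. In degree two, we can dispense with stability, provided that we use integral coefficients (see Theorem~\ref{thm:schur}). Since $[R]$ is perfect, the next result classifies its central extensions.

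\begin{theoremABC}\label{C}
For every $\mathrm{II}_1$ relation $R$, there is an isomorphism $\rmH_2([R];\bbZ)\cong\Hl_2(R;\bbZ)$.
\end{theoremABC}

The choice of coefficients matters. By Theorem~\ref{B}, every finite central extension of the full group of a stable relation splits. Actions of free groups behave differently (see Theorem~\ref{thm:treeable}).

\begin{theoremABC}\label{D}
If a treeable $\mathrm{II}_1$ relation is not hyperfinite, then its full group has a perfect central extension with kernel $\bbZ/m$ for every $m\geqslant2$. Thus a treeable $\mathrm{II}_1$ relation is hyperfinite if and only if its full group is acyclic.
\end{theoremABC}

The closest earlier work is that of Li~\cite{Li25}, who extended the methods of Szymik and Wahl~\cite{SW19} to express the homology of topological full groups through the homology of ample groupoids. By Stone duality, his theorems reduce our problem to one about measurable chains in which every point is a vertex of a bounded number of simplices. This complex is not complete for the $\ell^1$--norm, so that the approximation arguments of ergodic theory do not apply to it, even when $R$ is hyperfinite. Our main task is to compare it with its completion. Integral measurable chains are familiar from Gromov's foliated simplicial volume~\cite{Gro99,LP16}, and the bounded cohomology of measured groupoids has been studied by Sarti and Savini~\cite{SS}. For relations that are not stable, we do not determine the homology in degrees above two; Remark~\ref{rem:limits} explains the difficulty.

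{\bf Outline.} Section~\ref{sec:chains} introduces the two chain complexes, and Section~\ref{sec:K} relates one of them to full groups. Section~\ref{sec:filling} contains a filling theorem for finite cycles, which we obtain from Cartesian products of permutations. We apply it to the Schur multiplier in Section~\ref{sec:schur}, and Section~\ref{sec:examples} has examples where this group is non-zero. Stable relations, including the hyperfinite one, are the subject of Section~\ref{sec:stable}.

\section{Equivalence relations and their chains}\label{sec:chains}

We begin by fixing notation. Background on equivalence relations can be found in~\cite{KM04}.

We write $[n]=\{0,\dots,n\}$ and $\underline m=\{1,\dots,m\}$. For a set $V$, the free abelian groups $C_n(V)$ on $V^{n+1}$ form a simplicial abelian group, with boundary $\partial=\sum(-1)^id_i$. The {\it valence} of a chain $c$ at $v\in V$ is
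\[
\sum_{i=0}^n\ \sum_{\sigma\,:\,\sigma_i=v}|c(\sigma)|.
\]
If $U$ is another set, then $c\times U$ denotes the chain on $V\times U$ that consists of one copy of $c$ on each $V\times\{u\}$. We use this notation for measurable chains as well.

By a {\it relation} we mean a measure-preserving countable Borel equivalence relation $Q$ on a standard $\sigma$--finite measure space $(Z,\mu)$. Null sets are ignored. A relation is {\it finite} if its classes are finite, and {\it hyperfinite} if it is an increasing union of finite relations. The set $Q^{(n)}$ of $(n+1)$--tuples of equivalent points carries the measure
\[
\mu_n(M)=\int\#\{\sigma\in M\mid\sigma_i=x\}\,d\mu(x),
\]
which does not depend on $i$.

\begin{definition}
Let $A$ be $\bbZ$, $\bbR$, or $\bbR/\bbZ$, and let $|a|$ be the distance from $a\in A$ to $0$. We write $L_n(Q;A)$ for the group of measurable functions $c\colon Q^{(n)}\to A$ with $\|c\|=\int|c|\,d\mu_n<\infty$. We abbreviate $L_n(Q)=L_n(Q;\bbZ)$, and we let $B_n(Q)\leqslant L_n(Q)$ be the subgroup of chains of essentially bounded valence. The homology groups of $L_*(Q;A)$ and $B_*(Q)$ are denoted by $\Hl_*(Q;A)$ and $\Hv_*(Q)$.
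\end{definition}

The valence of $c$ has integral $(n+1)\|c\|$, so that it is finite almost everywhere. The simplicial operators act by summation over fibers, and they do not increase norms. The groups $L_n(Q;A)$ are complete. The vertices of a chain with integer coefficients form a set of finite measure. We will use three standard operations, both on finite and on measurable chains.

{\it Prisms.} Let $f$ and $g$ be maps defined on the vertices of an $n$--chain $c$. In the measurable case, we ask that they are Borel and have their graphs in $Q$. The operator
\[
h(\sigma)=\sum_{i=0}^n(-1)^i(f\sigma_0,\dots,f\sigma_i,g\sigma_i,\dots,g\sigma_n)
\]
satisfies $\partial h+h\partial=g_*-f_*$. We have $\|f_*c\|\leqslant\|c\|$ and $\|hc\|\leqslant(n+1)\|c\|$. If $c$ has valence at most $D$, and the fibers of $f$ and $g$ have at most $k$ elements, then $f_*c$ and $hc$ have valence at most $2(n+1)kD$.

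{\it Cones.} If $E$ is a finite relation, we can choose a base point in each class in a Borel way. Prefixing it to a tuple defines an operator $\kappa$ with $\|\kappa c\|\leqslant\|c\|$, and $\partial\kappa+\kappa\partial=\id$ in positive degrees. A $0$--chain $c$ with sum zero on each class satisfies $\partial\kappa c=c$. If the classes have bounded size, then $\kappa$ preserves $B_*(E)$.

{\it Normalization.} The chain complex of a simplicial abelian group has a natural endomorphism $N$, naturally homotopic to the identity, with $d_iN=0$ in degree $n$ for all $i<n$~\cite[III.2.4]{GJ99}. By naturality, $N$ and the homotopy are integral combinations of simplicial operators. They therefore multiply norms and valences by at most a constant that depends on $n$. We call a cycle $z$ {\it normalized} if $d_iz=0$ for all $i$. If $z$ is any cycle, then $Nz$ is normalized.

\begin{lemma}\label{lem:hyperfinite}
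If $Q$ is hyperfinite and $n\geqslant1$, then every cycle $z\in L_n(Q)$ bounds a chain of norm at most $2\|z\|$.
\end{lemma}

\begin{proof}
Let $z'$ be the restriction of $z$ to a finite subrelation that is so large that $(n+2)\|z-z'\|\leqslant\|z\|/2$. Since $\|\partial z'\|\leqslant(n+1)\|z-z'\|$, the cycle
\[
z-\partial\kappa z'=(z-z')+\kappa\partial z'
\]
has norm at most $\|z\|/2$, while $\|\kappa z'\|\leqslant\|z\|$. Iterate, and sum the geometric series.
\end{proof}

It is convenient to allow additional vertices. Given a countable-to-one Borel map $p\colon Z'\to Z$, we equip $Z'$ with the measure $M\mapsto\int\#(M\cap p^{-1}x)\,d\mu(x)$ and with the preimage of $Q$. If $Z'$ contains $Z$, and $p$ is a retraction, we call the result an {\it amplification} of $Q$. Amplifications of ergodic relations are ergodic. Recall that, in an ergodic relation, a set of finite measure can be moved into any set of at least that measure by an injection whose graph lies in the relation.

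\begin{lemma}\label{lem:morita}
Let $Q$ be an ergodic relation on a non-atomic space $Z$, and let $M\subseteq Z$ have positive measure. The inclusion of $Q|_M$ into $Q$ induces isomorphisms on $\Hv_*$ and on $\Hl_*(-;\bbZ)$. Integration identifies both $\Hv_0(Q)$ and $\Hl_0(Q;\bbZ)$ with $\bbR$.
\end{lemma}

\begin{proof}
Given a chain, cut the set of its vertices outside $M$ into finitely many pieces that can be moved into $M$. Together with the identity of $M$, this defines a retraction with bounded fibers. Pushing fillings forward proves injectivity, and prisms prove surjectivity.

For the second claim we may now amplify. By a prism, a $0$--chain $z$ is homologous to the function $\operatorname{sign}z(x)$ on $\{(x,k)\mid1\leqslant k\leqslant|z(x)|\}$. If $z$ has integral zero, then the positive and the negative points can be matched, and the matching is a filling of valence one. Clearly, every real number occurs as an integral.
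\end{proof}

\section{Algebraic K-theory and the homology of full groups}\label{sec:K}

In this section, we explain how chains of bounded valence govern the homology of a full group. The homology $\rmH_*(G)$ of a Hausdorff ample groupoid $G$ is that of the complex of compactly supported, continuous, integer-valued functions on the spaces $G^{(n)}$ of composable tuples~\cite{Mat12}. If the unit space is compact, the topological full group $\mathrm F(G)$ is the group of compact open bisections with full source and range. The groupoid has {\it comparison} if, whenever non-empty compact open sets of units satisfy $\nu(U)<\nu(V)$ for all non-zero invariant Radon measures $\nu$, some compact open bisection moves $U$ into $V$.

\begin{theorem}[{\bf\cite[Thms.~A and B]{Li25}}]\label{thm:Li}
Let $G$ be a minimal ample groupoid with comparison whose unit space is locally compact Hausdorff and has no isolated points. The connective K-theory spectrum $\rmK(G)$ of its permutative category of bisections satisfies
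\[
\rmH_*(\rmK(G))\cong\rmH_*(G)
\quad\text{and}\quad
\rmH_*(\Omega^\infty_0\rmK(G))\cong\rmH_*(\mathrm F(G)).
\]
\end{theorem}

\begin{proposition}\label{prop:spectrum}
For every $\mathrm{II}_1$ relation $R$, there is a $0$--connected spectrum $K$ such that $\rmH_n(K)\cong\Hv_n(R)$ for all $n\geqslant1$ and $\rmH_*(\Omega^\infty K)\cong\rmH_*([R])$.
\end{proposition}

\begin{proof}
Let $(X,\mu)$ be the underlying probability space. The group $[R]$ acts on the Stone space of the measure algebra of $X$. Let $G$ be the groupoid of germs of this action. Two elements $g$ and $g'$ have the same germ precisely on the clopen set that corresponds to $\{x\mid gx=g'x\}$. Hence $G$ is Hausdorff. Its compact open bisections correspond to the partial Borel bijections with graph in $R$, because these all extend to elements of $[R]$. In particular, $\mathrm F(G)=[R]$.

In the same way, the compact open subsets of $G^{(n)}$ correspond to the finite unions of subsets of $R^{(n)}$ on which all $n+1$ projections are injective. By the Lusin--Novikov theorem, these are the subsets whose indicator functions have bounded valence. The correspondence respects faces, so that $\rmH_*(G)\cong\Hv_*(R)$.

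There are no isolated units, because $\mu$ has no atoms. Ergodicity shows that finitely many translates of any non-null set cover $X$, so that $G$ is minimal. It also gives comparison, since $\mu$ defines an invariant Radon measure. Thus Theorem~\ref{thm:Li} applies. By Lemma~\ref{lem:morita}, we have $\pi_0\rmK(G)\cong\bbR$. Let $K$ be the fiber of the truncation $\rmK(G)\to\rmH\bbR$. The spectrum $\rmH\bbR$ is rational, so that its integral homology is concentrated in degree zero, and the claim follows.
\end{proof}

\section{Filling multiples of finite cycles}\label{sec:filling}

The cone on a large finite cycle has a vertex of large valence. We now show that this can be avoided if we fill many copies of the cycle at once.

\begin{theorem}\label{thm:filling}
For all $n\geqslant1$ and $D$, there is a $D'$ with the following property. If $V$ is a finite set, and $z\in C_n(V)$ is a cycle of valence at most $D$, then there is an $m\geqslant1$ such that $z\times\underline m$ bounds a chain in $C_{n+1}(V\times\underline m)$ of valence at most $D'$. For $n=1$, we can take $m=1$.
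\end{theorem}

\begin{proof}
In this proof, `bounded' means bounded in terms of $n$ and $D$.

Suppose first that $n=1$. Since $\partial((v,w,v)+(v,v,v))=(v,w)+(w,v)$, we may assume that $z$ has no negative coefficients. It is then a sum of closed walks $v_0,\dots,v_l=v_0$. For each of these, triangulate the polygon with corners $0,\dots,l$ in a zigzag, so that every corner lies in at most three triangles. The sum of $(v_0,v_0,v_0)$ and the resulting triangles $(v_i,v_j,v_k)$, with $i<j<k$, fills the walk.

In general, we may assume that $z$ is normalized and non-zero, after enlarging $D$. We first present $z$ as a branched cover of a sphere. Since $d_0z=0$, we can write
\[
z=\sum_{s\in S}\sigma^s-\sum_{s\in S}\bar\sigma^s
\]
without cancellation, and $|S|\leqslant D|V|$. Since $d_iz=0$, there are permutations $a_0,\dots,a_n$ of $S$ with $d_i\sigma^s=d_i\bar\sigma^{a_is}$. Let $G$ be the symmetric group of $S$, and let
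\[
G_j=\langle\,a_l^{-1}a_i\mid i,l\neq j\,\rangle\leqslant G.
\]
The $j$--th vertex of $\sigma^s$ is constant on each $G_j$--orbit in $S$, so that these orbits have at most $D$ elements. Therefore $G_j$ is a quotient of the free group of rank $n^2$ modulo the intersection of the kernels of all its actions on sets with at most $D$ elements. In particular, the order of $G_j$ is bounded.

For a finite $G$--set $U$, let $P(U)$ be the simplicial set with $n$--simplices $(u,+)$ and $(u,-)$ for $u\in U$, glued by $d_i(u,+)=d_i(a_iu,-)$. Its vertex set is $V(U)=\coprod_jU/G_j$. Whatever $U$ is, each vertex lies in a bounded number of the simplices $(u,\pm)$. For the one-point set, we get an $n$--sphere $P$ with two simplices $(+)$ and $(-)$ and fundamental cycle $o=(+)-(-)$. The formula $(\pm)\mapsto\sum_u(u,\pm)$ respects the gluing. Replacing each simplex by its tuple of vertices, we obtain a transfer homomorphism
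\[
\tau_U\colon\bbZ[P]\longrightarrow C_*(V(U))
\]
of simplicial abelian groups. We set $z_U=\tau_U(o)$. The evident map $\lambda\colon V(S)\to V$ has bounded fibers and sends $z_S$ to $z$.

Next, we compare these cycles for a Cartesian product and its factors. Let $*$ be the degenerate $n$--simplex at the $0$--th vertex of $P$, and let $\Delta$ be the diagonal of $P$. The two projections detect $\rmH_n(P\times P)$, so that there is a chain $\beta$ in $\bbZ[P\times P]=\bbZ[P]\otimes\bbZ[P]$, depending only on $n$, with
\[
\partial\beta=\Delta_*o-o\otimes*-*\otimes o.
\]
Here, tensor products are formed degreewise. Let $T$ be the set $G$ with the action by left translations. The chain $(\tau_S\otimes\tau_T)(\beta)$ on the set $V(S)\times V(T)$ has bounded valence, and its boundary is
\begin{equation}\label{eq:product}
\alpha_*(z_{S\times T})-\alpha'_*(z_S\times T)-\alpha''_*(S\times z_T).
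\end{equation}
The map $\alpha$ is induced by the projections of $S\times T$. The maps $\alpha'$ and $\alpha''$ are induced by sending an element $u$ of $T$ or $S$, respectively, to the $0$--th vertex of $(u,+)$. All three have bounded fibers.

Finally, the bijection $(s,g)\mapsto(gs,g)$ shows that the $G$--set $S\times T$ is a disjoint union of $|S|$ copies of $T$. Hence $z_{S\times T}$ is the image of $S\times z_T$ under a bijection of vertex sets. The first and third terms of~\eqref{eq:product} therefore cancel, up to the boundary of a prism of bounded valence. It follows that $\alpha'_*(z_S\times T)$ has a filling of bounded valence. Since
\[
|V(S)\times V(T)|\leqslant(n+1)^2D\,|V\times T|,
\]
there is a map $\gamma\colon V(S)\times V(T)\to V\times T$ with bounded fibers. Push the filling forward along $\gamma$, and add the prism from $\gamma\alpha'$ to $\lambda\times\id$. The result fills $z\times T$, and we take $m=|T|$.
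\end{proof}

\begin{remark}
Whether one can always take $m=1$ is a homological form of Gromov's question about linear null-bordisms, and we do not answer it. Manin and Weinberger~\cite{MW} construct fillings of bounded geometry and slightly superlinear size. The description of a cycle by permutations is classical; Gaifullin~\cite{Gai13} uses it to realize multiples of homology classes by covers of a fixed manifold.
\end{remark}

In an ergodic relation, the required copies are always at hand.

\begin{corollary}\label{cor:finite}
Let $Q$ be an ergodic relation on a non-atomic space, and let $E\subseteq Q$ be a finite relation on a subset of finite measure. For $n\geqslant1$, every cycle in $B_n(E)$ bounds in $B_*(Q)$. For $n=1$, it bounds in $B_*(E)$.
\end{corollary}

\begin{proof}
A Borel linear order identifies each $E$--class with some $\underline k$, and the cycle restricts to an element of $C_n(\underline k)$. This divides the classes into countably many types. Choose $m$ and a filling as in Theorem~\ref{thm:filling} for each type. The least points of the classes of one type form a set that we can split into $m$ parts of equal measure, and ergodicity lets us identify these parts within $Q$. This arranges the classes of that type into $m$--tuples, and we place the chosen filling on each tuple. The resulting chain has valence at most $D'$, and it is integrable because its vertices lie in a set of finite measure.
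\end{proof}

\section{Dual cells and the Schur multiplier}\label{sec:schur}

The star of a vertex in an integrable cycle is finite. In this section, we use this observation to rebuild a cycle from dual cells that are supported on finite relations, and we deduce Theorem~\ref{C}.

For a chain $z\in L_n(Q)$, consider the set
\[
Y(z)=\{(\sigma,k)\mid\sigma\in Q^{(n)},\ 1\leqslant k\leqslant|z(\sigma)|\}.
\]
For $y=(\sigma,k)$, we write $y_j=\sigma_j$ and $\varepsilon_z(y)=\operatorname{sign}z(\sigma)$. Using the map $y\mapsto y_0$, we adjoin $Y(z)$ to the space of $Q$ to get an amplification, in which $Y(z)$ has measure $\|z\|$. For $I\subsetneq[n]$, let $E_I$ be the relation on $Y(z)$ in which $y$ and $y'$ are equivalent if $y_j=y'_j$ for all $j\notin I$. These relations increase with $I$. They are finite, because the valence of $z$ is finite, and their classes have bounded size if $z\in B_n(Q)$.

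Given a family of chains $c_I$ indexed by sets of integers, we write
\[
c_{\partial I}=\sum_{i\in I}(-1)^{\#\{l\in I\,\mid\,l<i\}}\,c_{I\setminus\{i\}}.
\]

\begin{definition}
Let $n\geqslant1$, and let $z\in L_n(Q)$ be a normalized cycle. A {\it dual system} for $z$ is a family of chains $c_I\in L_{|I|}(E_I)$, for $I\subsetneq[n]$, with $c_\emptyset=\varepsilon_z$ and $\partial c_I=c_{\partial I}$ for $I\neq\emptyset$.
\end{definition}

Dual systems can be built by induction on $|I|$. Since $d_iz=0$, the function $\varepsilon_z$ has sum zero on each class of $E_{\{i\}}$. A matching of the positive and negative points in each class gives a chain $c_{\{i\}}$ of valence one. For $|I|\geqslant2$, the chain $c_{\partial I}$ is a cycle of positive degree on $E_I$, and any filling on $E_I$ will do. For example, we can use cones. If $z$ has bounded valence, so does the system obtained in this way.

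\begin{lemma}\label{lem:dual}
For every dual system, the cycles $z$ and $c_{\partial[n]}$ differ by the boundary of a chain of norm at most $\sum_I\|c_I\|$ in the amplification. If $z$ and all the $c_I$ have bounded valence, then so does this chain.
\end{lemma}

\begin{proof}
The points of a tuple in $E_I$ have the same coordinates $y_j$ for $j\notin I$. Let $J_I$ be the operator that appends these coordinates to the tuple, in their order, and let $J_{[n]}$ be the identity. We have
\[
\partial J_I(c_I)=J_I(c_{\partial I})+(-1)^{|I|+1}\sum_{i\notin I}(-1)^{\#\{l\notin I\,\mid\,l<i\}}J_{I\cup\{i\}}(c_I),
\]
where the first term is to be read as $z$ if $I$ is empty. Set
\[
W=\sum_{I\subsetneq[n]}\eta_I\,J_I(c_I),\qquad\eta_I=(-1)^{\binom{|I|}2+\sum_{i\in I}i}.
\]
For $i\in I\neq[n]$, the term $J_I(c_{I\setminus\{i\}})$ occurs twice in $\partial W$. The signs are opposite, because $\eta_I=(-1)^{|I|-1+i}\eta_{I\setminus\{i\}}$. Since $\eta_{[n]}=1$, what remains is $\partial W=z-c_{\partial[n]}$. The estimates follow from the formula for $W$.
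\end{proof}

There is a version of this construction for fillings. Suppose that $z$ is a boundary. After normalization and a change of sign, we may assume that $z=d_{n+1}w$ for a chain $w\in L_{n+1}(Q)$ with $d_iw=0$ for $i\leqslant n$. For $I\subsetneq[n+1]$, let $F_I$ be the finite relation given by equality of the coordinates outside $I$. We define it on $Y(w)$ if $n+1\notin I$, and on $Y(w)\sqcup Y(z)$ if $n+1\in I$. Given a dual system $(c_I)$ for $z$, we look for chains $e_I\in L_{|I|}(F_I)$ with $e_\emptyset=\varepsilon_w$ and
\begin{equation}\label{eq:relative}
\partial e_I=
\begin{cases}
e_{\partial I}&\text{if }\emptyset\neq I\subseteq[n],\\
e_{\partial I}+(-1)^{|I|}c_{I\setminus\{n+1\}}&\text{if }n+1\in I.
\end{cases}
\end{equation}
For $|I|=1$, the right-hand side takes the values $\pm1$ and has sum zero on each class of $F_I$, by the assumptions on the faces of $w$. A matching fills it. For $|I|\geqslant2$, the right-hand side is a cycle on $F_I$, once the equations for the smaller sets hold. The equations~\eqref{eq:relative} imply
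\begin{equation}\label{eq:bounds}
\partial\,e_{\partial[n+1]}=(-1)^{n+1}c_{\partial[n]}.
\end{equation}
For this conclusion, the chains $e_I$ with $|I|=n+1$ do not have to be supported on $F_I$.

\begin{proposition}\label{prop:low}
For every $\mathrm{II}_1$ relation $R$, the homomorphism $\Hv_n(R)\to\Hl_n(R;\bbZ)$ is bijective for $n\leqslant2$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:morita} settles the case $n=0$ and allows us to work in amplifications. Let $z$ be a normalized cycle of degree $n=1$ or $n=2$. Matchings and the last sentence of Corollary~\ref{cor:finite} produce a dual system of bounded valence. By Lemma~\ref{lem:dual}, this proves surjectivity.

Now suppose that $z$ has bounded valence and bounds in $L_*(R)$. Choose a dual system of bounded valence. We solve~\eqref{eq:relative} with bounded valence by using matchings for $|I|=1$, the last sentence of Corollary~\ref{cor:finite} for $|I|=2$, and the general statement of that corollary for $|I|=3$. The last case only occurs if $|I|=n+1$, where there is no condition on the support. By~\eqref{eq:bounds} and Lemma~\ref{lem:dual}, the cycle $z$ bounds a chain of bounded valence.
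\end{proof}

\begin{lemma}\label{lem:H1}
There is a constant $C$ such that every cycle $z\in L_1(R)$ bounds a chain in $L_2(R)$ of norm at most $C\|z\|$.
\end{lemma}

\begin{proof}
We may assume that $z$ is normalized. Take a dual system that consists of two matchings. Following one matching from the positive points and the other one from the negative points defines a transformation of $Y(z)$. Its orbit relation is hyperfinite and supports $c_{\partial[1]}$. Apply Lemmas~\ref{lem:hyperfinite} and~\ref{lem:dual}, and push the filling down from the amplification.
\end{proof}

\begin{theorem}\label{thm:schur}
For every $\mathrm{II}_1$ relation $R$, we have $\rmH_1([R];\bbZ)=0$ and
\[
\rmH_2([R];\bbZ)\cong\Hl_2(R;\bbZ).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:low} and Lemma~\ref{lem:H1}, the spectrum $K$ of Proposition~\ref{prop:spectrum} has $\rmH_1(K)=0$ and $\rmH_2(K)\cong\Hl_2(R;\bbZ)$. The Hurewicz theorem gives $\pi_1K=0$ and $\rmH_2(\Omega^\infty K)\cong\pi_2K\cong\rmH_2(K)$.
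\end{proof}

\section{Some non-amenable examples}\label{sec:examples}

We present two ways of detecting elements in the Schur multiplier. The first one uses the {\it bounded cohomology} $\rmH^*_{\mathrm b}(R)$, the cohomology of the complex $L^\infty(R^{(*)})$ that is dual to $L_*(R;\bbR)$. The argument is modeled on that of Matsumoto and Morita~\cite{MM85}.

\begin{proposition}
For every $\mathrm{II}_1$ relation $R$, evaluation on cycles embeds $\rmH^2_{\mathrm b}(R)$ into $\operatorname{Hom}(\Hl_2(R;\bbZ),\bbR)$.
\end{proposition}

\begin{proof}
Let $\omega$ be a bounded cocycle that vanishes on all integral cycles. Then $\ell(\partial c)=\langle\omega,c\rangle$ defines a homomorphism on the integral $1$--cycles, and $|\ell(z)|\leqslant C\|\omega\|_\infty\|z\|$ by Lemma~\ref{lem:H1}. It extends with the same bound to their rational span, then to the closure of that span, and then to $L_1(R;\bbR)$ by the Hahn--Banach theorem. The coboundary of the extension agrees with $\omega$ on integrable indicator functions, and hence everywhere.
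\end{proof}

\begin{example}
If $R$ is the orbit relation of a free action of $\Gamma$, then $\rmH^2_{\mathrm b}(\Gamma;\bbR)\to\rmH^2_{\mathrm b}(R)$ has a left inverse, given by integration over the probability space. For non-elementary hyperbolic groups, the source is infinite-dimensional~\cite{EF97}. Thus the Schur multiplier of $[R]$ has infinite rank for all of their free ergodic probability measure preserving actions.
\end{example}

The second way uses the integrality of the coefficients. It is based on the cocycle on a tree that goes back to Brooks~\cite{Bro81} and Monod--Shalom~\cite{MS03}.

\begin{theorem}\label{thm:treeable}
Let $R$ be a treeable $\mathrm{II}_1$ relation that is not hyperfinite. Then $\rmH_2([R];\bbZ)$ surjects onto $\bbZ/m$ for every $m\geqslant2$.
\end{theorem}

\begin{proof}
By Gaboriau's results~\cite{Gab00}, the cost of $R$ is greater than one, and the restriction to a suitable subset is treeable with normalized cost in $\{2,3,\dots,\infty\}$. By Hjorth's theorem~\cite[Cor.~1.2]{Hjo06}, this restriction is the orbit relation of a free action of a free group of that rank. In view of Lemma~\ref{lem:morita} and Theorem~\ref{thm:schur}, we may assume that $R$ itself is of this form. Let $a$ and $b$ be two of the free generators. Each orbit is a copy of the Cayley tree.

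For points $x,y,v$ in one orbit, set $q(x,y)(v)=1$ if the geodesic from $x$ to $y$ passes through $a^{-1}v,v,bv$ consecutively. Set it equal to $-1$ if the geodesic passes through these points in the reverse order, and to $0$ otherwise. The function
\[
\omega(\sigma)=q(\sigma_1,\sigma_2)-q(\sigma_0,\sigma_2)+q(\sigma_0,\sigma_1)
\]
vanishes away from the median of the triple $\sigma$, and its absolute value there is at most $3$. Consequently, the formula $\Phi(c)=\sum_\sigma c(\sigma)\omega(\sigma)$ converges absolutely and defines a homomorphism $\Phi\colon L_2(R)\to L_0(R)$. It vanishes on boundaries because $\omega$ is a cocycle.

We construct a cycle that $\Phi$ sends to the constant function $1$. For group elements $g$ and $g'$, let $[g]$ and $[g|g']$ be the indicator functions of the sets of all tuples $(x,gx)$ and $(x,gx,g'gx)$, respectively. Then $\partial[g|g']=[g']-[g'g]+[g]$. For the commutator $u=b^{-1}a^{-1}ba$, we therefore have $[u]=\partial c$, where $c$ is a finite integral combination of such chains. All sums involved in $\Phi(c)(v)$ are finite, so that
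\[
\Phi(c)(v)=\sum_xq(x,ux)(v)=1.
\]
Indeed, the word $u$ contains $ba$ once and does not contain $a^{-1}b^{-1}$.

On the other hand, $[u]$ is a cycle on the orbit relation of $u$, which is hyperfinite. By Lemma~\ref{lem:hyperfinite}, it bounds a chain $c'$ on that relation. An orbit of $u$ lies on a geodesic line, and this line passes through each point $v$ of the orbit as $bv,v,av$. The median of three points of the orbit is one of them. Hence $\omega$ vanishes on such triples, and $\Phi(c')=0$. The cycle $c-c'$ is as required.

To finish, reduce the values of $\Phi$ modulo $m$, and evaluate the resulting functions at an ultrafilter of the measure algebra. This gives a homomorphism $\Hl_2(R;\bbZ)\to\bbZ/m$ that sends the class of $c-c'$ to $1$.
\end{proof}

The corresponding quotients of the universal central extension of $[R]$ are the extensions in Theorem~\ref{D}. The second sentence of that theorem will follow once we have Theorem~\ref{A}.

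\section{Stable relations and the hyperfinite full group}\label{sec:stable}

In this section, we compute the homology of the full groups of all stable relations. An additional hyperfinite factor supplies the copies needed in Theorem~\ref{thm:filling}, and it does so for all dual cells at the same time.

As a model for $R_0$, we use the relation of eventual equality on $\Theta=\prod_{m\geqslant1}\underline m$, with the product of the uniform measures. We write $\Theta=\Theta_{\leqslant k}\times\Theta_{>k}$ for the splitting after the $k$--th coordinate. Let $E$ be a finite relation on a space of finite measure. We say that a chain on $E\times R_0$ has {\it finite type} if its restriction to $V\times\Theta$, for each $E$--class $V$, is of the form $c\times\Theta_{>k}$ with $c\in C_*(V\times\Theta_{\leqslant k})$. The integer $k$ may depend on $V$. This property is preserved by sums and by passage to a larger finite relation.

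\begin{lemma}\label{lem:finitetype}
For $n\geqslant1$, every cycle of finite type in $B_n(E\times R_0)$ bounds a chain of finite type in $B_{n+1}(E\times R_0)$.
\end{lemma}

\begin{proof}
For each class $V$, apply Theorem~\ref{thm:filling} to the cycle $c$ on $V\times\Theta_{\leqslant k}$. Choose a multiple $l>k$ of the resulting number $m$. The $l$--th factor of $\Theta$ splits into sets with $m$ elements, and so copies of the filling of $c\times\underline m$ fill $c\times\Theta_{>k}$. The bound on the valence is the same for all classes. As in Corollary~\ref{cor:finite}, only countably many choices have to be made, so that the result is measurable.
\end{proof}

\begin{proposition}\label{prop:room}
Let $Q$ be any relation, and let $z\in L_n(Q)$ be a cycle, where $n\geqslant1$. There is an amplification $Q'$ of $Q$ with the following properties.
\begin{enumerate}
\item[\upshape(1)] The cycle $z\times\Theta$ is homologous in $L_*(Q'\times R_0)$ to a cycle of bounded valence.
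\item[\upshape(2)] If $z$ has bounded valence and bounds in $L_*(Q)$, then $z\times\Theta$ bounds in $B_*(Q'\times R_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $z$ is normalized. Let $(c_I)$ be a dual system built from matchings and cones.

For (1), set $c'_I=c_I\times\Theta$ for $|I|\leqslant1$. By Lemma~\ref{lem:finitetype} and induction, we can extend this to a family of chains $c'_I\in B_{|I|}(E_I\times R_0)$ of finite type with $\partial c'_I=c'_{\partial I}$. The relations $E_I\times R_0$ are hyperfinite. Starting from $h_\emptyset=0$, we can therefore use Lemma~\ref{lem:hyperfinite} to find chains $h_I\in L_{|I|+1}(E_I\times R_0)$ with
\[
\partial h_I=c_I\times\Theta-c'_I-h_{\partial I};
\]
the right-hand side is a cycle by induction. Then $\partial h_{\partial[n]}=c_{\partial[n]}\times\Theta-c'_{\partial[n]}$. By Lemma~\ref{lem:dual}, the cycle $z\times\Theta$ is homologous to $c'_{\partial[n]}$.

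In the situation of (2), the chains $c_I\times\Theta$ have bounded valence and finite type. Using matchings and Lemma~\ref{lem:finitetype}, we solve the equations~\eqref{eq:relative} by chains $e_I\in B_{|I|}(F_I\times R_0)$ of finite type, with $\varepsilon_w\times\Theta$ and $c_I\times\Theta$ in place of $\varepsilon_w$ and $c_I$. The claim follows from~\eqref{eq:bounds} and Lemma~\ref{lem:dual}.
\end{proof}

A chain on a stable relation need not be of the form $z\times\Theta$, but it can be approximated by such chains. To see this, call two sequences in $\Theta^\bbN$ equivalent if their entries are $R_0$--equivalent and all but finitely many of them agree. This defines a hyperfinite $\mathrm{II}_1$ relation, which is isomorphic to $R_0$ by Dye's theorem~\cite{Dye59}. A stable relation $R$ can thus be realized on a space $X=X'\times\Theta^\bbN$, as the product of this relation with a relation on $X'$.

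For an even number $k$, let $M_k$ be the set of even numbers $\geqslant k$. Renumbering the coordinates outside $M_k$ in their order gives an isomorphism $X\cong X\times\Theta^{M_k}$ that respects the relations. We use it to define an endomorphism
\[
\varphi_k(z)=z\times\Theta^{M_k}
\]
of the complex $L_*(R;A)$. It preserves norms and bounds on the valence.

\begin{lemma}\label{lem:approx}
For every $z\in L_n(R;A)$, we have $\|z-\varphi_k(z)\|\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The set $R^{(n)}$ is the increasing union, over $l$, of the sets of tuples whose points agree in all $\Theta$--coordinates beyond the $l$--th. On each of these sets, integrable functions can be approximated by functions of finitely many coordinates. Hence the chains of the form $z'\times\Theta^{\{l+1,l+2,\dots\}}$ are dense. Such a chain is fixed by the isometry $\varphi_k$ as soon as $k>l$.
\end{proof}

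An Eilenberg swindle turns this approximation into a homology. The idea of summing infinitely many corrections whose supports have summable measures is already present in Fathi's work~\cite{Fat78} in degree one.

\begin{proposition}\label{prop:comparison}
If $R$ is a stable $\mathrm{II}_1$ relation, then $\Hv_n(R)\to\Hl_n(R;\bbZ)$ is bijective for all $n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:morita}, we may assume that $n\geqslant1$ and work in amplifications. Let $w$ be any integral chain on $R$. Choose even numbers $k_1<k_2<\cdots$ such that $\|w-\varphi_{k_j}(w)\|\leqslant2^{-j}$. Write $\psi_j=\varphi_{k_j}$ and $\psi_0=0$. For $c=w$ and for $c=\partial w$, the sums
\[
\rho(c)=\sum_{j\geqslant0}(c-\psi_jc)\times\{j\},
\qquad
\Psi(c)=\sum_{j\geqslant0}(\psi_{j+1}c-\psi_jc)\times\{j\}
\]
are integrable chains on the amplification with space $X\times\{0,1,2,\dots\}$. Both constructions commute with $\partial$, and both chains have bounded valence if $c$ does. The map $t(x,j)=(x,\max(j-1,0))$ has fibers with at most two elements, and
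\[
\Psi(c)=c\times\{0\}+\rho(c)-t_*\rho(c).
\]
If $c$ is a cycle, then a prism shows that $\Psi(c)$ is homologous to $c$. This prism has bounded valence if $c$ does.

On the sheet $X\times\{j\}$, split off the $\Theta$--coordinate with index $k_{j+1}$. This identifies the disjoint union of the relations on the sheets with a product $Q\times R_0$. The index $k_{j+1}$ lies in $M_{k_{j+1}}$, and also in $M_{k_j}$ if $j\geqslant1$. Hence
\[
\Psi(w)=w'\times\Theta\quad\text{and}\quad\Psi(\partial w)=\partial w'\times\Theta
\]
for a chain $w'$ on $Q$. Note that $Q'\times R_0$ is contained in an amplification of $R$ for every amplification $Q'$ of $Q$.

If $w$ is an $n$--cycle, then so is $w'$, and Proposition~\ref{prop:room}(1) shows that $w$ is homologous to a cycle of bounded valence. If $\partial w$ is an $n$--cycle of bounded valence, then so is $\partial w'$, and Proposition~\ref{prop:room}(2) shows that $\partial w$ bounds a chain of bounded valence. These two statements are surjectivity and injectivity.
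\end{proof}

\begin{proposition}\label{prop:real}
If $R$ is a stable $\mathrm{II}_1$ relation, then $\Hl_n(R;\bbZ)\to\Hl_n(R;\bbR)$ is bijective for all $n$.
\end{proposition}

\begin{proof}
The quotient of the two complexes is $L_*(R;\bbR/\bbZ)$, and we show that it has no homology. Let $z$ be a non-zero $n$--cycle in it. Choose $k$ with $\|z-\varphi_k(z)\|\leqslant\|z\|/4$, and split off one coordinate to write $\varphi_k(z)=z'\times\Theta$. Let $f_m$ be the self-map of $\Theta$ that resets the $m$--th coordinate to $1$. The image of $z'\times\Theta$ under $\id\times f_m$ has norm
\[
\int\frac{|mz'|}m\,d\mu_n\leqslant\int\min\Bigl(|z'|,\frac1{2m}\Bigr)\,d\mu_n.
\]
By dominated convergence, this is at most $\|z\|/4$ for large $m$. Using the prism from the identity to $\id\times f_m$, we have written $z$ as the boundary of a chain of norm at most $(n+1)\|z\|$, plus a cycle of norm at most $\|z\|/2$. Iteration and completeness show that $z$ is a boundary.
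\end{proof}

\begin{theorem}\label{thm:stable}
For every stable $\mathrm{II}_1$ relation $R$, the group $[R]$ has the integral homology of the product
\[
\prod_{n\geqslant2}\rmK\bigl(\Hl_n(R;\bbR),n\bigr)
\]
of Eilenberg--Mac Lane spaces. In positive degrees, this homology is the free graded-commutative $\bbQ$--algebra on $\bigoplus_{n\geqslant2}\Hl_n(R;\bbR)$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:comparison} and~\ref{prop:real}, the spectrum $K$ of Proposition~\ref{prop:spectrum} has $\rmH_n(K)\cong\Hl_n(R;\bbR)$ for $n\geqslant1$. This group vanishes for $n=1$ by Lemma~\ref{lem:H1}. All of these groups are uniquely divisible. The rationalization of $K$ is therefore a homology isomorphism between connective spectra, and hence an equivalence. A rational spectrum is the product of the Eilenberg--Mac Lane spectra on its homology groups. The last sentence is the usual computation of the homology of rational Eilenberg--Mac Lane spaces.
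\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The relation $R_0$ is stable. By Lemma~\ref{lem:hyperfinite} and Proposition~\ref{prop:real}, we have $\Hl_n(R_0;\bbR)=0$ for $n\geqslant1$. Now apply Theorem~\ref{thm:stable}.
\end{proof}

\begin{corollary}
The full group of a stable $\mathrm{II}_1$ relation $R$ is acyclic if and only if $\rmH^n_{\mathrm b}(R)=0$ for all $n\geqslant1$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:stable}, and our computations in degrees zero and one, the group $[R]$ is acyclic if and only if the augmented complex $L_*(R;\bbR)\to\bbR\to0$ is exact. By the closed range theorem, a complex of Banach spaces is exact if and only if its dual is. The dual is exact at $\bbR$ and at $L^\infty(X)$ by ergodicity.
\end{proof}

\begin{example}
Let $R$ be a $\mathrm{II}_1$ relation that comes from a free action of a group $\Gamma$. Constant coefficients and integration exhibit the $\ell^1$--bar complex of $\Gamma$ as a retract of $L_*(R\times R_0;\bbR)$. For $n\geqslant2$, the $n$--th $\ell^1$--homology group of $\Gamma$ is thus a direct summand of $\rmH_n([R\times R_0];\bbZ)$. The fundamental groups of closed hyperbolic $n$--manifolds, which have positive simplicial volume, show that full groups of stable relations can have non-zero homology in any degree $n\geqslant2$.
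\end{example}

\begin{remark}\label{rem:limits}
We do not know if Proposition~\ref{prop:comparison} holds without stability. Corollary~\ref{cor:finite} groups unrelated dual cells together, and the relations generated by different such groupings need not be finite. We can therefore use it only in the last step of the induction, and this is why Proposition~\ref{prop:low} stops in degree two. If Theorem~\ref{thm:filling} holds with $m=1$ for all $n$, then the proof of that proposition applies in all degrees.
\end{remark}

\begin{thebibliography}{Mat12}

\bibitem[Bro81]{Bro81} R. Brooks. Some remarks on bounded cohomology. Riemann surfaces and related topics, 53--63. Ann. of Math. Stud. 97. Princeton University Press, 1981.

\bibitem[Dye59]{Dye59} H.A. Dye. On groups of measure preserving transformations. I. Amer. J. Math. 81 (1959) 119--159.

\bibitem[Dye63]{Dye63} H.A. Dye. On groups of measure preserving transformations. II. Amer. J. Math. 85 (1963) 551--576.

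\bibitem[Eig81]{Eig81} S.J. Eigen. On the simplicity of the full group of ergodic transformations. Israel J. Math. 40 (1981) 345--349.

\bibitem[EF97]{EF97} D.B.A. Epstein, K. Fujiwara. The second bounded cohomology of word-hyperbolic groups. Topology 36 (1997) 1275--1289.

\bibitem[Fat78]{Fat78} A. Fathi. Le groupe des transformations de $[0,1]$ qui pr\'eservent la mesure de Lebesgue est un groupe simple. Israel J. Math. 29 (1978) 302--308.

\bibitem[Gab00]{Gab00} D. Gaboriau. Co\^ut des relations d'\'equivalence et des groupes. Invent. Math. 139 (2000) 41--98.

\bibitem[Gai13]{Gai13} A. Gaifullin. Universal realisators for homology classes. Geom. Topol. 17 (2013) 1745--1772.

\bibitem[GJ99]{GJ99} P.G. Goerss, J.F. Jardine. Simplicial homotopy theory. Progress in Mathematics 174. Birkh\"auser, 1999.

\bibitem[Gro99]{Gro99} M. Gromov. Metric structures for Riemannian and non-Riemannian spaces. Progress in Mathematics 152. Birkh\"auser, 1999.

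\bibitem[HM83]{HM83} P. de la Harpe, D. McDuff. Acyclic groups of automorphisms. Comment. Math. Helv. 58 (1983) 48--71.

\bibitem[Hjo06]{Hjo06} G. Hjorth. A lemma for cost attained. Ann. Pure Appl. Logic 143 (2006) 87--102.

\bibitem[JS87]{JS87} V.F.R. Jones, K. Schmidt. Asymptotically invariant sequences and approximate finiteness. Amer. J. Math. 109 (1987) 91--114.

\bibitem[KM04]{KM04} A.S. Kechris, B.D. Miller. Topics in orbit equivalence. Lecture Notes in Math. 1852. Springer, 2004.

\bibitem[Li25]{Li25} X. Li. Ample groupoids, topological full groups, algebraic K-theory spectra and infinite loop spaces. Forum Math. Pi 13 (2025). arXiv:2209.08087.

\bibitem[LP16]{LP16} C. L\"oh, C. Pagliantini. Integral foliated simplicial volume of hyperbolic 3-manifolds. Groups Geom. Dyn. 10 (2016) 825--865.

\bibitem[MW]{MW} F. Manin, S. Weinberger. Quantitative PL bordism. arXiv:2311.16389.

\bibitem[MM85]{MM85} S. Matsumoto, S. Morita. Bounded cohomology of certain groups of homeomorphisms. Proc. Amer. Math. Soc. 94 (1985) 539--544.

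\bibitem[Mat12]{Mat12} H. Matui. Homology and topological full groups of \'etale groupoids on totally disconnected spaces. Proc. Lond. Math. Soc. 104 (2012) 27--56.

\bibitem[MS03]{MS03} N. Monod, Y. Shalom. Negative curvature from a cohomological viewpoint and cocycle superrigidity. C. R. Math. Acad. Sci. Paris 337 (2003) 635--638.

\bibitem[OW80]{OW80} D.S. Ornstein, B. Weiss. Ergodic theory of amenable group actions. I. The Rohlin lemma. Bull. Amer. Math. Soc. 2 (1980) 161--164.

\bibitem[SS]{SS} F. Sarti, A. Savini. Measurable bounded cohomology of measured groupoids. arXiv:2304.07765.

\bibitem[SW19]{SW19} M. Szymik, N. Wahl. The homology of the Higman--Thompson groups. Invent. Math. 216 (2019) 445--518.

\end{thebibliography}
\end{document}
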